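\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cD}{\mathcal D}

\title{Linearity of large-type triangle Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the triangle Artin group $A_{M,N,P}$ embeds in $GL_6(\R)$ whenever $M,N,P\geq3$, and that every Artin group of large type, of any rank, embeds in its Iwahori--Hecke algebra. Both proofs follow the size of a vector along a geodesic of the Deligne complex and show that it always grows at half of the maximal rate or more.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a finite simplicial graph with vertex set $S$ and a label $m_{st}\geq2$ on each edge. Its \emph{Artin group} is
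\[A_\Gamma=\langle \sigma_s\ (s\in S)\mid \underbrace{\sigma_s\sigma_t\sigma_s\cdots}_{m_{st}}=\underbrace{\sigma_t\sigma_s\sigma_t\cdots}_{m_{st}}\ \text{ for each edge }st\rangle.\]
It has \emph{large type} if all labels are at least $3$. When $\Gamma$ is a triangle with labels $M,N,P$, we obtain the \emph{triangle Artin group} $A_{M,N,P}$.

In \cite{J1,J2}, Jankiewicz establishes residual finiteness for the triangle Artin groups with $M\leq N\leq P$ and $M>2$ or $N>3$. In \cite{Mey}, Meyer adds the groups $A_{2,3,2n}$ with $n>3$. These arguments use splittings as graphs of free groups and do not produce faithful representations. Linearity, which implies residual finiteness, is known in spherical type by work of Bigelow, Krammer, Cohen \& Wales and Digne \cite{Big,Kra,CW,Dig}. It is also known for $A_{3,3,3}$, which lies in a braid group \cite{KP}. Beyond that case the usual route through compact special cube complexes is closed, since no large-type triangle Artin group is virtually cocompactly cubulated \cite{HJP}. Our first theorem gives linearity for this whole family, in a dimension that does not depend on the labels.

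\begin{theorem}\label{t:triangle}
If $M,N,P\geq3$, then $A_{M,N,P}$ embeds in $GL_6(\R)$.
\end{theorem}

The matrices are written down in \eqref{e:action}. The same dimension suffices for a family of arbitrarily large rank. A graph is \emph{chordal} if it has no induced cycle of length at least four.

\begin{theorem}\label{t:chordal}
If $A_\Gamma$ has large type and $\Gamma$ is chordal with no complete subgraph on four vertices, then $A_\Gamma$ embeds in $GL_6(\R)$.
\end{theorem}

These representations factor through the \emph{Iwahori--Hecke algebra} $H_\Gamma$, the quotient of the group algebra of $A_\Gamma$ over $\R(q)$ by the relations $(\sigma_s-1)(\sigma_s+q)=0$. Whether an Artin group injects into its Hecke algebra is a long-standing question. In \cite{LX}, Lehrer \& Xi answer it for free groups and for dihedral Artin groups. Recent work of OpenAI \cite{OAI} gives a faithful categorical action of every Artin group, but this does not exclude cancellation in a linear representation. We settle the question in large type with no restriction on the graph.

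\begin{theorem}\label{t:hecke}
If $A_\Gamma$ has large type, then $A_\Gamma\to H_\Gamma^\times$ is injective.
\end{theorem}

We do not treat triangles with a label $2$, so the linearity of Meyer's groups is not decided here. Neither is linearity in large type outside the range of Theorem \ref{t:chordal}.

\subsection{Proof strategy}

We metrize the Deligne complex of Charney \& Davis \cite{CD} as if every label were $3$. A vector $\mathbf v$ in a suitable module defines a function $\varphi$ on this complex, which records the size of $\mathbf vg$ on the chamber labeled $g$. We normalize $\varphi$ to have slope at most $1$, and aim to prove that it increases along geodesics leaving the base point.

As in other valuation arguments, such as Krammer's \cite{Kra}, the danger is cancellation among leading terms. We do not try to control the fastest term alone. We keep all terms of slope greater than $1/2$. At a vertex of the complex these lie in a two-dimensional subspace, and cancellation is governed by a $2\times2$ determinant. A factorization argument in $\R[q^{\pm1}]$ shows that this determinant vanishes only for group elements of at most three syllables, and only in positions where the path would turn through an angle less than $\pi$. This cannot happen on a geodesic.

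Section 2 contains the determinant calculation and Section 3 converts it into a statement about angles. Sections 4, 5 and 6 prove Theorems \ref{t:triangle}, \ref{t:chordal} and \ref{t:hecke} respectively. All modules are right modules. We use freely van der Lek's theorem \cite{vdL} that the Artin group of an induced subgraph embeds in $A_\Gamma$.

\section{The dihedral groups $A_m$}

Put $\F=\R(q)$ and $R=\R[q^{\pm1}]$, and let a bar denote the involution $q\mapsto q^{-1}$. Fix $m\geq3$, and let $A_m$ be the Artin group on two generators $a,b$ with label $m$. Set
\[c=4\cos^2(\pi/m),\qquad Y=Y(m)=\frac{cq}{(1+q)^2},\qquad \Phi=(1+q)^2(1-Y).\]
Then $\bar Y=Y$. The polynomial $\Phi=q^2-2\cos(2\pi/m)q+1$ is irreducible in $R$, and $\Phi(-1)=c$.

\subsection{A six-dimensional algebra}

\begin{definition}
Let $\cD_m$ be the $\F$-algebra generated by idempotents $e,f$ subject to
\begin{equation}\label{e:rel}
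efe-Ye=fef-Yf.
\end{equation}
Let $H_a$ be the span of $1,e$, and let $H_b$ be the span of $1,f$.
\end{definition}

The next lemma will let us check \eqref{e:rel} on generators of a module.

\begin{lemma}\label{l:normal}
Let $e,f$ be idempotent operators on a vector space. The vectors on which the two sides of \eqref{e:rel} agree form a subspace invariant under $e$ and $f$.
\end{lemma}
\begin{proof}
The difference of the two sides is $r=(e-f)\bigl(1-Y-(e-f)^2\bigr)$, and $(e-f)^2$ commutes with $e$ and $f$. Hence $er=r(1-f)$ and $fr=r(1-e)$.
\end{proof}

The algebra $\cD_m$ is spanned by $1,e,f,ef,fe,efe$. It has characters $\chi_0$ and $\chi_1$, sending both idempotents to $0$ and to $1$ respectively, and an absolutely irreducible representation
\[\rho(e)=\begin{pmatrix}0&0\\0&1\end{pmatrix},\qquad \rho(f)=\begin{pmatrix}1-Y&Y\\1-Y&Y\end{pmatrix}.\]
Thus $\cD_m\cong\F\times\F\times M_2(\F)$, and the six words form a basis.

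\begin{lemma}[Lehrer--Xi \cite{LX}]\label{l:burau}
The assignment $a\mapsto1-(1+q)e$, $b\mapsto1-(1+q)f$ defines a homomorphism $A_m\to\cD_m^\times$, and $\rho$ is faithful on $A_m$.
\end{lemma}
\begin{proof}
We recall the reason. The maps $\chi_0,\chi_1,\rho$ are standard representations of the dihedral Hecke algebra \cite[Section 8.3]{GP}, so the Artin relation holds. In another basis
\[\rho(a)=\begin{pmatrix}-q&-1\\0&1\end{pmatrix},\qquad\rho(b)=\begin{pmatrix}1&0\\-cq&-q\end{pmatrix}.\]
At $q=-1$ these matrices generate in $PSL_2(\R)$ the Hecke triangle group $\mathbb Z/2*\mathbb Z/m$ if $m$ is odd, and its subgroup $\mathbb Z*\mathbb Z/(m/2)$ if $m$ is even. This identifies the image with $A_m$ modulo its center. A nontrivial central element has nonzero exponent sum, so its image under $\rho$ has determinant different from $1$.
\end{proof}

From now on we regard $A_m$ as a subgroup of $\cD_m^\times$.

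\subsection{Recognizing short elements}

\begin{lemma}\label{l:shape}
For $g\in A_m$, let $\delta=\chi_1(g)=\det\rho(g)$, a power of $-q$. There are $\mu,\xi\in\F$ with
\begin{equation}\label{e:norm}
\rho(g)=\begin{pmatrix}\mu&Y\xi\\-(1-Y)\delta\bar\xi&\delta\bar\mu\end{pmatrix},\qquad \mu\bar\mu+Y(1-Y)\xi\bar\xi=1.
\end{equation}
Moreover $\xi\in(1+q)R$, and $\omega:=\mu-(1-Y)\xi$ lies in $R$.
\end{lemma}
\begin{proof}
Let $J=\operatorname{diag}(Y,1-Y)$. The identity $XJ\bar X^{T}=J$ holds for $X=\rho(a)$ and $X=\rho(b)$, hence for $X=\rho(g)$. Comparing $X^{-1}=J\bar X^TJ^{-1}$ with the adjugate formula gives \eqref{e:norm}.

The identity element has $(\omega,\xi)=(1,0)$. With $z=(-q)^j$, right multiplication by $a^j$ and by $b^j$ sends $(\omega,\xi)$ to
\[\bigl(\omega+(1-Y)(1-z)\xi,\ z\xi\bigr)\quad\text{and}\quad\bigl(\omega,\ \xi+(z-1)(\omega+\xi)\bigr)\]
respectively. Both maps preserve $R\times(1+q)R$, because $1+q$ divides $z-1$.
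\end{proof}

Left multiplication by $a$ fixes $(\mu,\xi)$ and multiplies $\delta$ by $-q$. By Lemma \ref{l:burau}, the pair $(\mu,\xi)$ therefore determines the coset $\langle a\rangle g$. For $g=b^ja^l$, with $z=(-q)^j$ and $z'=(-q)^l$, this pair is
\begin{equation}\label{e:short}
\mu=Y+z(1-Y),\qquad \xi=z'(z-1).
\end{equation}
Note also that the powers of $-q$ are exactly the units of $R$ that take the value $1$ at $q=-1$.

\begin{lemma}\label{l:recognize}
Let $g\in A_m$.
\begin{enumerate}
\item If $\omega=1$, then $g\in\langle a\rangle\langle b\rangle$.
\item If $(\mu-Y)(\bar\mu-Y)=(1-Y)^2$, then $g\in\langle a\rangle\langle b\rangle\langle a\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Substituting $\mu=1+(1-Y)\xi$ in \eqref{e:norm} gives $(1+\xi)(1+\bar\xi)=1$. So $z=1+\xi$ is a unit of $R$ with $z(-1)=1$, and \eqref{e:short} holds with $z'=1$.

(2) The element $Q=(1+q)^2(\mu-Y)=(1+q)^2\omega+\Phi\xi-cq$ lies in $R$ and has $Q(-1)=c$. The hypothesis says that $Q\bar Q=\Phi\bar\Phi$. Since $\Phi$ is irreducible and is an associate of $\bar\Phi$, we get $Q=z\Phi$ for a unit $z$, and $z(-1)=1$. Hence $z=(-q)^j$ and $\mu=Y+z(1-Y)$. Now \eqref{e:norm} becomes
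\[\xi\bar\xi=(z-1)(\bar z-1).\]
If $j=0$, then $\xi=0$ and we are done. Suppose $j\neq0$. The roots of $z-1$ lie on the unit circle, so each of its irreducible factors in $R$ is an associate of its own conjugate. Unique factorization gives $\xi=z'(z-1)$ for a unit $z'$. Then
\[\omega=1+(1-Y)(z-1)(1-z').\]
At $q=-1$ the function $1-Y$ has a double pole and $z-1$ has a simple zero. Since $\omega\in R$, this forces $z'(-1)=1$. So \eqref{e:short} holds.
\end{proof}

The following lemma is what rules out cancellation later on. Products of subspaces denote linear spans.

\begin{lemma}\label{l:key}
Let $g\in A_m$ and $0\neq h\in H_a$.
\begin{enumerate}
\item If $hg\in H_aH_b$, then $g\in\langle a\rangle\langle b\rangle$.
\item If $hg\in H_bH_a$, then $g\in\langle a\rangle\langle b\rangle\langle a\rangle$.
\end{enumerate}
The same holds with $a$ and $b$ exchanged.
\end{lemma}
\begin{proof}
The functional
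\[\tau(x)=\chi_1(x)-\chi_0(x)+Y^{-1}\operatorname{tr}\rho\bigl((1-e-f)x\bigr)\]
vanishes on $1,e,f,ef,fe$, hence on $H_aH_b$ and $H_bH_a$. By \eqref{e:norm}, the bilinear form $(h,h')\mapsto\tau(hgh')$ on $H_a$ has, in the basis $(1-e,e)$, the matrix
\[B=\begin{pmatrix}\mu-1&-(1-Y)\xi\\ \delta(1-Y)\bar\xi&\delta(1-\bar\mu)\end{pmatrix}.\]

(1) The space $H_aH_b$ is invariant under left multiplication by $H_a$, so we may assume that $h=1-e$ or $h=e$. Then $\tau(hg)=0$ says that one of the row sums $\omega-1$ and $\delta(1-\bar\omega)$ of $B$ vanishes. Either way $\omega=1$, and Lemma \ref{l:recognize}(1) applies.

(2) The space $H_bH_a$ is invariant under right multiplication by $H_a$, so $\tau(hgH_a)=0$ and $\det B=0$. This means that $(\mu-1)(\bar\mu-1)=(1-Y)^2\xi\bar\xi$. Eliminating $\xi\bar\xi$ with \eqref{e:norm} gives $(\mu-Y)(\bar\mu-Y)=(1-Y)^2$, and Lemma \ref{l:recognize}(2) applies.

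The last assertion follows from the automorphism of $\cD_m$ exchanging $e$ and $f$.
\end{proof}

\section{Geodesics in the Deligne complex}

\subsection{The complex}

Let $A=A_\Gamma$ have large type. Let $W$ be the Coxeter group on $S$ in which $st$ has order $3$ when $st$ is an edge of $\Gamma$, and infinite order otherwise. It has no finite standard subgroup of rank three. Its Davis complex $\Sigma$ consists of the Cayley graph with regular Euclidean hexagons attached, and is CAT(0) by Moussong's theorem \cite[Chapter 12]{Dav}. Walls and half-spaces are convex, and each wall has a neighborhood isometric to its product with an interval. In particular, a geodesic that meets a wall either lies in it or meets it transversally in one point.

Let $K\subset\Sigma$ be the fundamental chamber, which is convex, and let $o\in K$ be the vertex of the Cayley graph that it contains. The \emph{mirror} $K_s$ is the set of points of $K$ fixed by $s$. If $st$ is an edge, then $K_s\cap K_t$ is the center of a hexagon. We call this point a \emph{corner}. Near a corner, $K$ is a sector of angle $\pi/3$. Define
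\[D=(A\times K)/\!\sim,\qquad (g,p)\sim(g',p)\iff g^{-1}g'\in\langle\sigma_s:p\in K_s\rangle.\]
We write $[g,p]$ for its points and $gK$ for its chambers. The complex $D$ is connected and has finitely many shapes of cells. So any two points are joined by a geodesic, and that geodesic is a finite union of straight segments \cite[Chapter I.7]{BH}.

Let $C\subset\R^2$ be a sector of angle $\pi/3$ with sides $C_a$ and $C_b$. The link of a corner with label $m$ is the metric graph $L_m$ whose points are the classes $[g,d]$, with $g\in A_m$ and $d\in C$ a unit vector. Here $[g,d]=[gr,d]$ when $r\in\{a,b\}$ and $d\in C_r$.

\begin{lemma}\label{l:pieces}
A geodesic of $D$ is a finite concatenation of pieces, each contained in one chamber, such that consecutive pieces meet in one of the following ways.
\begin{itemize}
\item \emph{Crossing.} The geodesic passes from $gK$ to $g\sigma_s^nK$, with $n\neq0$, at a point of $K_s$ that is not a corner. The copies of the two pieces in $K$ and $sK$ form a geodesic of $\Sigma$.
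\item \emph{Turn.} The pieces meet at a corner, and their directions at the corner are at distance at least $\pi$ in its link.
\end{itemize}
\end{lemma}
\begin{proof}
Subdivide at each corner, where the condition on the link is the usual one for a local geodesic. Near any other point of a mirror, $D$ is the product of the mirror with a star having one ray for each power of $\sigma_s$. The geodesic projects to a constant speed geodesic in each factor. If the speed in the star is positive, we subdivide and get a crossing. If it is zero, the geodesic runs inside the mirror and no change of chamber is needed.
\end{proof}

\subsection{Turning at a corner}

Let $s_a,s_b$ be the reflections in the sides of $C$. They generate a group $W_0$ of order six, with longest element $w_0$. For $r\in\{a,b\}$, let $r'$ denote the other letter.

\begin{definition}
A basis $(E_w)_{w\in W_0}$ of $\cD_m$ is \emph{standard} if, for both choices of $r$, the elements $E_1,E_{s_r}$ span $H_r$ and the elements $E_1,E_{s_a},E_{s_b},E_{s_rs_{r'}}$ span $H_rH_{r'}$. The \emph{support} of $h\in\cD_m$ is the set of $w$ for which $E_w$ occurs in $h$.
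\end{definition}

In the next lemma, $\nu$ should be thought of as a direction of steepest descent. The term $E_w$ arrives at the corner with slope $\langle\nu,wd\rangle$ and leaves with slope $-\langle\nu,wd'\rangle$.

\begin{lemma}\label{l:turn}
Fix a standard basis and unit vectors $\nu,d,d'\in C$, with $\nu$ in the interior of $C$. Put
\[I=\{w\in W_0:\langle\nu,wd\rangle>\tfrac12\},\qquad O=\{w\in W_0:-\langle\nu,wd'\rangle\geq\tfrac12\}.\]
\begin{enumerate}
\item An element supported in $I$ lies in $H_a\cup H_b$.
\item An element whose support misses $O$ lies in $H_aH_b\cup H_bH_a$.
\item Let $h\neq0$ be supported in $I$, and let $g\in A_m$. If $[1,d]$ and $[g,d']$ are at distance at least $\pi$ in $L_m$, then the support of $hg$ meets $O$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi_r,\theta_r,\theta'_r$ be the angles that $\nu,d,d'$ make with $C_r$. For each vector the two angles sum to $\pi/3$, and $0<\psi_r<\pi/3$. So we can choose $t,r\in\{a,b\}$ with
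\[\theta'_t\leq\psi_t,\qquad \theta_r+\psi_r\leq\pi/3.\]
If the second inequality is an equality, then both choices of $r$ are allowed, and we take $r\neq t$.

(1) The angle between $\nu$ and $s_{r'}d$ is $\theta_{r'}+\psi_{r'}\geq\pi/3$. If $w$ has length at least two, the angle between $\nu$ and $wd$ is also at least $\pi/3$. Hence $I\subset\{1,s_r\}$, and an element supported in $I$ lies in $H_r$.

(2) The vector $\nu^*=-w_0\nu$ is the reflection of $\nu$ in the bisector of $C$. It makes an angle less than $\pi/3$ with $d'$, and the angle $\pi/3-\psi_t+\theta'_t\leq\pi/3$ with $s_td'$. So $O$ contains $w_0$ and $w_0s_t=s_ts_{t'}$. An element whose support misses $O$ therefore lies in $H_{t'}H_t$.

(3) Suppose not. Then $h\in H_r$ and $hg\in H_{t'}H_t$. If $r\neq t$, Lemma \ref{l:key}(1) gives $g\in\langle r\rangle\langle t\rangle$. The two points of $L_m$ are then joined by a path of length
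\[\theta_r+\pi/3+\theta'_t\leq\pi/3+2\psi_t<\pi.\]
If $r=t$, Lemma \ref{l:key}(2) gives $g\in\langle r\rangle\langle r'\rangle\langle r\rangle$, and there is a path of length
\[\theta_r+2\pi/3+\theta'_r\leq2\pi/3+\theta_r+\psi_r<\pi.\]
The last inequality is strict by our choice of $r$. Both cases contradict the hypothesis.
\end{proof}

We will apply this to a maximum $\varphi$ of finitely many convex functions of one variable. Call one of these functions \emph{leading} at a point if it equals $\varphi$ there. The left slope of a leading function is at least the left slope of $\varphi$, and the right slope of $\varphi$ is at least the right slope of any leading function.

\section{Linearity of $A_{M,N,P}$}

In this section $\Gamma$ is a triangle with vertex set $\mathbb Z/3=\{1,2,3\}$ and labels at least $3$. Let $m_k$ be the label of the edge opposite to $k$, and put $Y_k=Y(m_k)$.

\subsection{The representation}

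Let $\K=\F(u,v)$, where $u,v$ are indeterminates, and define
\[\lambda_{i+1,i}=u,\qquad\lambda_{i,i+1}=v+(1-Y_i)(1-Y_{i+1})u^{-1}.\]
Let $V$ be the $\K$-vector space with basis $x_1,x_2,x_3,y_1,y_2,y_3$. For $\{i,j,k\}=\{1,2,3\}$, set
\begin{equation}\label{e:action}
\begin{gathered}
x_ie_i=y_ie_i=y_i,\qquad x_je_i=x_j,\qquad y_je_i=Y_kx_j+\lambda_{kj}x_k,\\
\sigma_i=1-(1+q)e_i.
\end{gathered}
\end{equation}
For labels $(3,3,3)$ this is a form of the principal series of the affine Hecke algebra of type $\tilde A_2$. Letting the $Y_k$ vary independently is a deformation of the kind studied by Etingof, Oblomkov \& Rains \cite{ER,EOR}. We verify what we need directly.

\begin{lemma}\label{l:rep}
The formulas \eqref{e:action} define a representation of $A_\Gamma$. With $e=e_i$ and $f=e_j$, the space $V$ is a free $\K\otimes\cD_{m_k}$-module on the generator $y_k$.
\end{lemma}
\begin{proof}
Each $e_i$ fixes its image, so it is idempotent. By cyclic symmetry we may take $k=3$. Then
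\begin{equation}\label{e:corner}
\begin{aligned}
y_3e_1&=\lambda_{23}x_2+Y_2x_3,&\qquad y_3e_1e_2&=\lambda_{23}y_2+Y_2x_3,\\
y_3e_2&=\lambda_{13}x_1+Y_1x_3,& y_3e_2e_1&=\lambda_{13}y_1+Y_1x_3.
\end{aligned}
\end{equation}
Since $\lambda_{ij}\lambda_{ji}=uv+(1-Y_i)(1-Y_j)$, we also have
\begin{equation}\label{e:top}
y_3(e_1e_2e_1-Y_3e_1)=(uv+1-Y_3)x_3=y_3(e_2e_1e_2-Y_3e_2).
\end{equation}
Thus $y_3$ generates $V$ under $e_1,e_2$, and \eqref{e:rel} holds on all of $V$ by Lemma \ref{l:normal}. The module is free because it has dimension six. The Artin relations follow from Lemma \ref{l:burau}.
\end{proof}

\subsection{Measuring vectors}

The chamber $K$ is now an equilateral triangle, which we scale to have side $1$. Let $o_1,o_2,o_3$ be its corners and $p_1,p_2,p_3$ its barycentric coordinates, so that $K_i=\{p_i=0\}$. The reflection $s_i$ in $K_i$ replaces $p_i$ by $-p_i$ and each other $p_j$ by $p_j+p_i$.

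Choose $\alpha,\beta>0$ such that $\alpha/\beta$ is a transcendental number in $(1/2,2)$ and $\alpha^2-\alpha\beta+\beta^2=3/4$. Give $\K$ the non-archimedean absolute value that is trivial on $\F$ and has $\log|u|=\alpha$ and $\log|v|=\beta$. Its residue field is $\F$. Assign affine functions to the basis vectors by
\[\ell(x_i)=\alpha p_{i+1}+\beta p_{i-1},\qquad\ell(y_i)=\ell(x_i)+(\alpha+\beta)p_i.\]
All six have gradient of length $1$. For $p\in K$ and a nonzero vector $\mathbf v=\sum c_{\mathbf b}\mathbf b$, written in the given basis, define
\[N_p(\mathbf v)=\max_{\mathbf b}\bigl(\log|c_{\mathbf b}|+\ell(\mathbf b)(p)\bigr).\]
The basis vectors attaining this maximum are \emph{leading} at $p$.

\subsubsection{On a mirror}
For fixed $i$, split the basis into three pairs $(\mathbf b,\mathbf b')$ as follows.
\[\begin{array}{c|c|c|c}
\mathbf b&\mathbf b'&\lambda&\kappa\\ \hline
x_i&y_i&1&\alpha+\beta\\
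y_{i+1}&x_{i-1}&\lambda_{i-1,i+1}&2\alpha-\beta\\
y_{i-1}&x_{i+1}&\lambda_{i+1,i-1}&2\beta-\alpha
\end{array}\]
The values of $\log|\lambda|$ are $0,\alpha,\beta$. In each row $\kappa>0$, and substitution gives
\begin{equation}\label{e:reflect}
\log|\lambda|+\ell(\mathbf b')=\ell(\mathbf b)\circ s_i=\ell(\mathbf b)+\kappa p_i.
\end{equation}
We have $\mathbf b'e_i=\mathbf b'$. We also have $\mathbf be_i=\lambda\mathbf b'$, apart from the extra term $Y_kx_j$ when $\mathbf b=y_j$. Since $\ell(x_j)\leq\ell(y_j)$ on $K$, the operator $e_i$ does not increase $N_p$ for $p\in K_i$. Neither do $\sigma_i^{\pm1}$, and so they preserve $N_p$. Consequently
\[\varphi_{\mathbf v}([g,p])=N_p(\mathbf vg)\]
is a well-defined function on $D$, convex on each chamber.

If $p\in K_i$ is not a corner, the extra terms are strictly smaller. Up to strictly smaller terms, $\sigma_i^n$ then acts on each pair by
\begin{equation}\label{e:block}
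\mathbf b\mapsto\mathbf b+(z-1)\lambda\mathbf b',\qquad\mathbf b'\mapsto z\mathbf b',\qquad z=(-q)^n.
\end{equation}
This map preserves $N_p$ on the span of the pair.

\subsubsection{At a corner}
By cyclic symmetry it suffices to consider $o_3$. Identify the tangent sector of $K$ at $o_3$ with $C$, so that $s_a=s_1$ and $s_b=s_2$. Use the standard basis
\[(E_w)=(1,\ e_1,\ e_2,\ e_1e_2,\ e_2e_1,\ e_1e_2e_1-Y_3e_1),\]
and let $(\mathbf b_w)=(y_3,x_2,x_1,y_2,y_1,x_3)$, in the same order. By \eqref{e:corner} and \eqref{e:top}, each $y_3E_w$ has $N_{o_3}=\alpha+\beta$, with $\mathbf b_w$ as its only leading basis vector.

Write a nonzero vector as $\mathbf v=y_3h$ with $h\in\K\otimes\cD_{m_3}$. Divide $h$ by one of its coefficients of largest absolute value, and pass to the residue field. The result is a nonzero element $\tilde h\in\cD_{m_3}$, defined up to a scalar, which we call the \emph{reduction} of $\mathbf v$. The leading basis vectors of $\mathbf v$ at $o_3$ are the $\mathbf b_w$ with $w$ in the support of $\tilde h$. For $g\in A_{m_3}$, the reduction of $\mathbf vg$ is $\tilde hg$.

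Let $-\nu$ be the gradient of $\ell(y_3)$. By \eqref{e:reflect}, the derivative of $\ell(\mathbf b_w)$ in a direction $d$ is
\begin{equation}\label{e:slope}
-\langle\nu,wd\rangle.
\end{equation}
Also by \eqref{e:reflect}, $\ell(y_3)\circ s_i-\ell(y_3)$ is a positive multiple of $p_i$ for $i=1,2$. This says that $\nu$ lies in the interior of $C$.

\subsection{The proof of Theorem \ref{t:triangle}}

\begin{lemma}\label{l:growth}
Let $\gamma$ be a unit speed geodesic between two distinct corners of $D$, and let $0\neq\mathbf v\in V$. If the initial slope of $\varphi_{\mathbf v}\circ\gamma$ is at least $1/2$, then all of its one-sided slopes are greater than $1/2$.
\end{lemma}
\begin{proof}
First we show that no $\ell(\mathbf b)$ has slope exactly $1/2$ on a piece of $\gamma$. Between consecutive corners, $\gamma$ unfolds to a straight segment joining two vertices of the equilateral tiling of the plane. So each piece is parallel to a nonzero lattice vector $\mathbf n$. Slope $1/2$ would give an equation
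\[3(j\alpha+l\beta)^2=|\mathbf n|^2(\alpha^2-\alpha\beta+\beta^2),\qquad j,l\in\mathbb Z.\]
The two sides are quadratic forms of different ranks with rational coefficients, so this contradicts the transcendence of $\alpha/\beta$.

The function $\varphi_{\mathbf v}\circ\gamma$ is convex on each piece. It remains to show that, where two pieces meet, a left slope greater than $1/2$ forces a right slope of at least $1/2$. At such a point every leading basis vector has incoming slope greater than $1/2$.

Case 1: a crossing of $K_i$. Choose a pair $(\mathbf b,\mathbf b')$ containing a leading basis vector. By \eqref{e:reflect}, the incoming slope of $\mathbf b$ is at least that of $\mathbf b'$, and the two slopes are exchanged on the next piece. If $\mathbf b'$ is leading, then both slopes exceed $1/2$, and by \eqref{e:block} the pair still contains a leading basis vector after the crossing. If only $\mathbf b$ is leading, then $\mathbf b'$ is leading after the crossing, since $z\neq1$. Its outgoing slope is the incoming slope of $\mathbf b$.

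Case 2: a turn. Let $d,d'\in C$ be the directions from the corner along the incoming and outgoing pieces, and let the chamber change by $g\in A_m$. The incoming velocity is $-d$. By \eqref{e:slope}, the reduction $\tilde h$ of the current vector is supported in the set $I$ of Lemma \ref{l:turn}. By Lemmas \ref{l:pieces} and \ref{l:turn}(3), the support of $\tilde hg$ meets $O$. So some leading basis vector has outgoing slope at least $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:triangle}]
The subgroup $\langle\sigma_1,\sigma_2\rangle$ acts faithfully on $V$ by Lemmas \ref{l:burau} and \ref{l:rep}. Let $g$ lie outside this subgroup, and join the distinct corners $[1,o_3]$ and $[g,o_3]$ by a geodesic. The vector $x_3$ is an eigenvector of $\sigma_1$ and $\sigma_2$, with reduction $E_{w_0}$. By Lemma \ref{l:turn}(2), $\varphi_{x_3}$ has initial slope at least $1/2$, whichever chamber the geodesic enters. Lemma \ref{l:growth} gives $N_{o_3}(x_3g)>N_{o_3}(x_3)$. Hence $g$ acts nontrivially, and $V$ is faithful.

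The matrix entries are rational functions of $q,u,v$ with real algebraic coefficients. Substituting three algebraically independent real numbers gives an embedding in $GL_6(\R)$.
\end{proof}

\section{Linearity for chordal graphs}

We glue the representations of Section 4 along their dihedral subgroups, inserting a transcendental parameter as in Shalen's treatment of amalgams \cite{Sha}.

\begin{proof}[Proof of Theorem \ref{t:chordal}]
A \emph{$2$-tree} is a graph obtained from a triangle by repeatedly attaching a new triangle along an existing edge. The graph $\Gamma$ can be built one vertex at a time, joining each new vertex to a clique with at most two vertices. Each such step can be carried out inside a $2$-tree by attaching one, two or three triangles in succession. So $\Gamma$ is an induced subgraph of a $2$-tree. Labeling the additional edges by $3$, we may assume that $\Gamma$ is a $2$-tree. The incidence graph of its edges and triangles is then a tree, and those containing a given vertex form a subtree.

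For a triangle $T$, let $V_T$ be the $A_T$-module of Section 4. For an edge $\epsilon$ with label $m$, let $U_\epsilon=\K\otimes\cD_m$. If $\epsilon\subset T$, Lemma \ref{l:rep} gives an isomorphism of $A_\epsilon$-modules $J_{T,\epsilon}\colon U_\epsilon\to V_T$. For each such pair choose a nonzero element $n_{T,\epsilon}\in M_2(\F)\subset\cD_m$ with square zero. Its column space, which is also its kernel on column vectors, is a line in $\F^2$. For fixed $\epsilon$ we choose these lines distinct from each other and from the eigenlines of $\rho(e)$ and $\rho(f)$.

Let $n_{T,\epsilon}$ act on $U_\epsilon$ by left multiplication, which commutes with the right action of $A_\epsilon$. Adjoin an indeterminate $t$, and identify $U_\epsilon$ with $V_T$ by $J_{T,\epsilon}\circ(1+tn_{T,\epsilon})$. This defines a six-dimensional representation of $A_\Gamma$ over $\K(t)$.

Fix an edge $\epsilon_0$. The subgroup $A_{\epsilon_0}$ acts faithfully. Any $g\notin A_{\epsilon_0}$ can be written as $g_1\cdots g_r$ with $g_i\in A_{T_i}$, where
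\[\epsilon_0,\ T_1,\ \epsilon_1,\ \dots,\ T_r,\ \epsilon_r=\epsilon_0\]
is a path in the incidence graph. Take $r$ minimal. Then $T_i\neq T_{i+1}$, and $g_i\notin A_{\epsilon_i}$ whenever $\epsilon_{i-1}=\epsilon_i$. Put $n_i=n_{T_i,\epsilon_{i-1}}$ and $n_i'=n_{T_i,\epsilon_i}$, and define
\[G_i\colon U_{\epsilon_{i-1}}\to U_{\epsilon_i},\qquad G_i(h)=J_{T_i,\epsilon_i}^{-1}\bigl(J_{T_i,\epsilon_{i-1}}(h)\,g_i\bigr).\]
The action of $g$ on $U_{\epsilon_0}$ is a polynomial in $t$. Up to sign, its coefficient of $t^{2r}$ is
\begin{equation}\label{e:leading}
(n_r'G_rn_r)\circ\dots\circ(n_1'G_1n_1).
\end{equation}

We claim that $n_i'G_i$ is injective on the right ideal $n_iU_{\epsilon_{i-1}}$. The space $H_aH_b\cap M_2(\F)$ is spanned by $(1-e)f$ and $e(1-f)$. Its only elements of rank one are the multiples of these two, and their column spaces are eigenlines of $\rho(e)$. Hence $n_i\cD_m$ meets $H_aH_b$ trivially, and likewise $H_bH_a$.

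Let $0\neq h\in n_iU_{\epsilon_{i-1}}$. In the complex $D$ of $T_i$, join the corner belonging to $\epsilon_{i-1}$ to the $g_i$-translate of the corner belonging to $\epsilon_i$ by a geodesic. These corners are distinct. The reduction of $h$, and of each of its translates by $A_{\epsilon_{i-1}}$, is a nonzero element of $n_i\cD_m$. So the initial slope is at least $1/2$ by Lemma \ref{l:turn}(2), and the final slope exceeds $1/2$ by Lemma \ref{l:growth}. By Lemma \ref{l:turn}(1), the reduction of $G_i(h)$ has the form $h'g'$ with $0\neq h'\in H_a\cup H_b$ and $g'\in A_{\epsilon_i}$. The column space of $\rho(h')$ contains an eigenline of $\rho(e)$ or $\rho(f)$, so $n_i'h'g'\neq0$. This proves the claim.

Since $T_i\neq T_{i+1}$, the map $n_{i+1}$ is injective on $n_i'U_{\epsilon_i}$. Therefore \eqref{e:leading} is nonzero and $g$ acts nontrivially. Finally, the matrices $n_{T,\epsilon}$ may be chosen with rational entries, and we substitute algebraically independent real numbers for $q,u,v,t$.
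\end{proof}

\section{Embedding in the Hecke algebra}

Now let $A=A_\Gamma$ be any Artin group of large type, and let $W,\Sigma,K,o,D$ be as in Section 3. We repeat the argument of Section 4 in an infinite-dimensional module, with distance from $o$ in place of the affine functions $\ell$.

\subsection{The module}

Let $V$ be the $\F$-vector space with basis $(T_w)_{w\in W}$, and let $<$ be the Bruhat order. Write $V_{<w}$ and $V_{\leq w}$ for the spans of the $T_y$ with $y<w$ and $y\leq w$. We use the lifting property: if $ws<w$ and $y\leq w$, then $ys\leq w$. The following lemma is an instance of the flatness discovered by Etingof \& Rains \cite{ER}.

\begin{lemma}\label{l:module}
There are idempotent operators $e_s$ on $V$ such that $e_s,e_t$ satisfy \eqref{e:rel} with $Y=Y(m_{st})$ for every edge $st$, and such that
\[T_{ws}e_s\in T_w+V_{<w}\quad\text{and}\quad T_we_s\in V_{\leq w}\qquad\text{whenever }ws<w.\]
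\end{lemma}
\begin{proof}
We define $T_{ws}e_s$ and $T_we_s$ for all right descents $s$ of $w$, by induction on the length of $w$. The descents generate a finite group, so $w\neq1$ has one or two of them. Choose one descent $s$ and put $T_{ws}e_s=T_w$.

Suppose there is a second descent $t$. Then $st$ is an edge and $w=usts$, where $u$ is minimal in $w\langle s,t\rangle$. By induction and the lifting property,
\[T_ue_se_te_s\in T_w+V_{<w},\qquad T_ue_te_s\in T_{wt}+V_{<wt},\]
and $e_t$ is already defined on $V_{<wt}$, which it maps into $V_{<w}$. There is therefore a unique value of $T_{wt}e_t$ for which \eqref{e:rel} holds on $T_u$. It lies in $T_w+V_{<w}$.

For each descent $r$, write $T_{wr}e_r=T_w+\mathbf m$ with $\mathbf m\in V_{<w}$. By the lifting property, $\mathbf me_r$ has been defined and lies in $V_{\leq w}$. Put $T_we_r=T_w+\mathbf m-\mathbf me_r$. This completes the induction.

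By construction $e_r^2=e_r$ on $T_u$ whenever $ur>u$, and hence also on $T_ue_r$. These vectors span $V$. For an edge $st$, relation \eqref{e:rel} holds on $T_u$ for every $u$ that is minimal in $u\langle s,t\rangle$. These vectors generate $V$ under $e_s,e_t$, so the relation holds everywhere by Lemma \ref{l:normal}.
\end{proof}

By Lemma \ref{l:burau}, the operators $\sigma_s=1-(1+q)e_s$ make $V$ a module over $H_\Gamma$.

\subsection{Measuring vectors}

For $p\in K$ put $f_w(p)=d_\Sigma(o,wp)$. For $\mathbf v=\sum c_wT_w\neq0$, let
\[N_p(\mathbf v)=\max\{f_w(p):c_w\neq0\},\]
and call the elements $w$ attaining this maximum \emph{leading} at $p$.

\begin{lemma}\label{l:bruhat}
If $y\leq w$, then $f_y(p)\leq f_w(p)$, with equality only if $yp=wp$.
\end{lemma}
\begin{proof}
We may assume that $w=ry$ for a reflection $r$ whose wall separates $wK$ from both $o$ and $yK$. Reflecting the part of $[o,wp]$ beyond the wall gives a path of the same length from $o$ to $yp$. Unless $wp$ lies on the wall, this path meets the wall transversally and turns back, so it is not a geodesic.
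\end{proof}

Fix $p\in K$. Let $W_p$ be its stabilizer in $W$. Let $\cD_p$ be $\F$, the span of $1$ and $e_s$, or $\cD_{m_{st}}$, according as $p$ lies in no mirror, only in $K_s$, or in $K_s\cap K_t$. The triangularity in Lemma \ref{l:module} gives a decomposition into free modules of rank one,
\[V=\bigoplus_uT_u\cD_p,\]
where $u$ runs over the minimal representatives of $W/W_p$. Write $\mathbf v=\sum_uT_uh_u$, and choose $u$ with $h_u\neq0$ and $f_u(p)$ maximal.

By Lemma \ref{l:bruhat}, no other summand $T_{u'}h_{u'}$ involves a basis vector $T_{uw}$ with $w\in W_p$, since that would force $up=u'p$. So the coefficients of these $T_{uw}$ in $\mathbf v$ are the coordinates of $h_u$ in a basis $(E_w)_{w\in W_p}$ of $\cD_p$ that does not depend on $\mathbf v$. This basis is unitriangular, for the Bruhat order, with respect to products of idempotents along reduced words. In particular $E_1=1$, and the basis is standard if $p$ is a corner. We conclude that
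\begin{equation}\label{e:germ}
N_p(\mathbf v)=f_u(p),\quad\text{and }uw\text{ is leading at }p\iff w\in\operatorname{supp}h_u.
\end{equation}
An element $g\in\langle\sigma_s:p\in K_s\rangle$ replaces each $h_u$ by $h_ug$, so it preserves $N_p$. Hence
\[\varphi([g,p])=N_p(T_1g)\]
is a well-defined function on $D$.

\subsection{The proof of Theorem \ref{t:hecke}}

\begin{proof}
Let $1\neq g\in A$, and let $\gamma$ be a unit speed geodesic from $[1,o]$ to $[g,o]$, divided into pieces as in Lemma \ref{l:pieces}. We show by induction that $\varphi\circ\gamma$ has slope at least $1/2$ at the start of every piece. On the first piece its slope is $1$.

Each piece projects to a geodesic $p(t)$ in $K$, and each translate $wp(t)$ is a geodesic in $\Sigma$. By the CAT(0) inequality, the functions $f_w(p(t))$ and $f_w(p(t))^2-t^2$ are convex. The same is then true of $\varphi(\gamma(t))$ and $\varphi(\gamma(t))^2-t^2$. The second statement prevents $\varphi\circ\gamma$ from having constant slope $1/2$ on the piece. So an initial slope of at least $1/2$ gives a final slope greater than $1/2$.

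Let $p$ be the point of $K$ where this piece meets the next. Choose $u$ and $h_u$ for the current vector as in \eqref{e:germ}. For every $w$ in the support of $h_u$, the function $f_{uw}$ has incoming slope greater than $1/2$.

Case 1: a crossing of $K_s$, with the chamber changing by $\sigma_s^n$. The incoming slope of $f_u$ is at least that of $f_{us}$, because $f_u\leq f_{us}$ with equality at $p$. The two pieces unfold to a geodesic of $\Sigma$. By convexity, the outgoing slope of $f_{us}$ is at least the incoming slope of $f_u$, and the same holds with $u$ and $us$ exchanged. If $s\in\operatorname{supp}h_u$, then both outgoing slopes exceed $1/2$, and one of $u,us$ is still leading because $h_u\sigma_s^n\neq0$. Otherwise $h_u$ is a nonzero scalar. Then $h_u\sigma_s^n$ is not a scalar, so $us$ is leading after the crossing, and its outgoing slope exceeds $1/2$.

Case 2: a turn, with directions $d,d'$ and the chamber changing by $g'\in A_m$. Near $p$ the complex $\Sigma$ is a Euclidean plane. Let $\nu$ be the initial direction of the geodesic $[p,u^{-1}o]$. Since $u$ is minimal in $uW_p$, the point $u^{-1}o$ lies strictly on the same side as $K$ of the two walls bounding the sector $C$. So $\nu$ is in the interior of $C$. By the first variation formula, $f_{uw}$ has incoming slope $\langle\nu,wd\rangle$ and outgoing slope $-\langle\nu,wd'\rangle$. Thus $h_u$ is supported in $I$, and the support of $h_ug'$ meets $O$ by Lemma \ref{l:turn}(3). By \eqref{e:germ}, some leading element has outgoing slope at least $1/2$.

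This completes the induction. It follows that
\[N_o(T_1g)\geq\tfrac12\,d_D([1,o],[g,o])>0=N_o(T_1).\]
So $g$ acts nontrivially on the $H_\Gamma$-module $V$, and its image in $H_\Gamma$ is not $1$.
\end{proof}

\end{document}
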